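\documentclass[journal,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\code}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\OU}{\mathsf P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\PM}{P_{\rm MAP}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\mmse}{mmse}

\title{Optimal Scaling of Reed-Muller Codes on the BEC\\ and on Every Symmetric Channel but the BSC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider Reed-Muller codes of length $N$ whose rate stays away from zero and one, under block-MAP decoding. Hassani, Kudekar, Ordentlich, Polyanskiy and Urbanke showed that on the binary erasure channel (BEC) and the binary symmetric channel (BSC) the error probability rises from $\delta$ to $1-\delta$ within a window of width $N^{-1/2+o(1)}$. Their argument does not locate the window. We determine its width, location and shape for the BEC, and more generally for every binary memoryless symmetric channel other than the BSC. The error probability is $\Phi(\sqrt{N/V}(R-C))+o(1)$, where $R$ is the rate, $C$ the capacity and $V$ the dispersion. No code does better. In particular, on these channels the transition width and the gap to capacity of Reed-Muller codes both have the optimal order $1/\sqrt N$. The case of the BSC remains open.
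\end{abstract}

\section{Introduction}
Suppose that a Reed-Muller (RM) code of length $N$ and constant rate is used over a binary memoryless symmetric (BMS) channel, with block maximum-a-posteriori (block-MAP) decoding. As the channel deteriorates, the error probability climbs from zero to one. For the BEC and the BSC, the minimum-distance bound of Tillich and Z\'emor \cite{TZ} confines this climb to a window of width $N^{-1/4+o(1)}$. Using the weight distribution, Hassani et al.\ \cite{HKOPU} reduced the width to $O(N^{-1/2+\kappa})$ for every $\kappa>0$. They also raised the problem of showing that, on the BEC, the window lies within $O(1/\sqrt N)$ of capacity.

RM codes are now known to achieve capacity on the BEC \cite{KKMPSU} and on all BMS channels, under bit-MAP \cite{RP} and block-MAP decoding \cite{AS}; see also \cite{PSZ,PR}. The gaps to capacity obtained in these works decay no faster than a power of $1/\log N$. A gap $N^{-\gamma}$ on the BEC, for some $\gamma>0$, is stated as a conjecture in \cite{BLRS}.

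We prove that RM codes meet the normal approximation of \cite{Strassen,PPV}, which describes the best possible codes, on every BMS channel except the BSC. For the BEC this removes the $\kappa$ from the result of \cite{HKOPU}, gives the exact constant, and places the window at capacity. It also proves the conjecture of \cite{BLRS} for every $\gamma<1/2$, at rates bounded away from zero and one.

The proof shows that decoding is all-or-nothing. First we deform the channel away from the BSC, keeping its capacity fixed, and show that the excess equivocation decays very quickly along the deformation. As a result almost every bit is either decoded or entirely unknown. We then show that the unknown bits support a subcode of essentially the same rate as the whole code. By Wei's theorem on generalized Hamming weights, this is possible only if almost no bit or almost every bit is unknown.

The first step needs a channel of the same capacity that is strictly harder than the given one. The BSC is the one channel for which there is none, so we do not improve on \cite{HKOPU} for the BSC itself. A BSC followed by erasures of any fixed probability in $(0,1)$ is covered.

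\section{Preliminaries}
\noindent\textbf{Codes and Channels.} Logarithms are natural. Let $\code=\RM(r,m)$, with length $N=2^m$, dimension $K$ and rate $R=K\ln2/N$. The code is doubly transitive, its minimum distance is $2^{m-r}$, and its dual is $\RM(m-r-1,m)$. We write $|x|$ for the Hamming weight of a binary word and for the Euclidean norm of a real vector.

We identify a BMS channel $W$ with the law of its log-likelihood ratio (LLR) $\ell\in(-\infty,\infty]$ under input $0$. Put
\[
\theta=\tanh(\ell/2),\qquad s(\ell)=\frac1{1+e^{\ell}},\qquad \imath(\ell)=\ln\frac2{1+e^{-\ell}}.
\]
Given $|\theta|$, the sign of $\theta$ is negative with probability $(1-|\theta|)/2$. The capacity and the dispersion are $C(W)=\E\,\imath(\ell)$ and $V(W)=\Var\imath(\ell)$. Since $\imath\le\ln 2$ and $\E e^{-\imath}\le1$, the third absolute moment of $\imath$ is universally bounded. Convergence of channels means weak convergence of the law of $|\theta|$. A channel is a BSC if $|\theta|$ is almost surely constant.

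Throughout, $W_*$ is a fixed BMS channel that is not a BSC, $m\to\infty$, and $R\to C(W_*)$. Thus $0<C(W_*)<\ln2$, $V(W_*)>0$ and $r=m/2+O(\sqrt m)$. Statements are for large $m$. Constants $c>0$ and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $W_*$.

\smallskip
\noindent\textbf{Block-MAP Decoding and Equivocation.} Let $X$ be a uniform codeword, $Y$ the channel output, and $\PM(W)$ the error probability of the block-MAP decoder. By symmetry we may compute as if the all-zero word had been sent, so that $\ell=(\ell_1,\dots,\ell_N)$ is i.i.d. Define
\[
f(\ell)=\ln\sum_{x\in\code}e^{-\langle x,\ell\rangle},\qquad
\mu_\ell(x)=e^{-\langle x,\ell\rangle-f(\ell)},\qquad
\pi_i=\mu_\ell(x_i=1)=-\partial_if .
\]
Then $\mu_\ell$ is the posterior and $f=-\ln\Pr(X|Y)$. The Hessian of $f$ is the covariance matrix of $\mu_\ell$, so $f$ is convex and $\partial_i^2f\le1/4$. The equivocation and its excess are
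\[
F(W)=\frac{H(X|Y)}N=\frac{\E f}N,\qquad \Delta(W)=F(W)-(R-C(W))_+\ge0 .
\]
Finally let $D=NR-\sum_i\imath(\ell_i)$. Then $\rho=e^{f-D}$ is the likelihood ratio of $Y$ against the product of its marginals, and so $\E\rho^{-1}\le1$.

\smallskip
\noindent\textbf{Extrinsic Estimates.} Write $\pi_i=s(\ell_i+\lambda_i)$. The extrinsic LLR $\lambda_i$ does not depend on $\ell_i$, and it is the LLR of the BMS channel $X_i\to Y_{\sim i}$. Let
\[
a_i=\tanh(\lambda_i/2),\qquad q=\E a_i^2=\E a_i,\qquad v=\min(q,1-q),\qquad \nu=\E\,a_i^2(1-a_i^2).
\]
Fix a smooth nondecreasing function $\phi$ that equals $0$ on $[-1,1/3]$ and $1$ on $[2/3,1]$, and put $\phi_i=\phi(a_i)$. Then
\begin{equation}\label{eq:boolean}
\E|\phi_i-a_i^2|+\E\,\phi_i(1-\phi_i)+\E\big(\pi_i-s(\ell_i)(1-\phi_i)\big)^2\lesssim\nu .
\end{equation}
Indeed, if $|a_i|\le1/3$ then $|\pi_i-s(\ell_i)|\lesssim|a_i|$. If $a_i\ge2/3$ then $\E[\pi_i|a_i]\le e^{-\lambda_i}\lesssim1-a_i$. The remaining event has probability $O(\nu)$.

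\smallskip
\noindent\textbf{Comparing Channels.} The BSC with $\theta^2=\alpha$ has capacity $J(\alpha)=\sum_{n\ge1}\frac{\alpha^n}{2n(2n-1)}$. Put $G_W(\alpha)=\E J(\theta^2\alpha)$. For $0\le\alpha<1$,
\[
G_W(\alpha)=C(W)\alpha-\alpha(1-\alpha)k_W(\alpha),\qquad
k_W(\alpha)=\sum_{n\ge2}\frac{\E\theta^{2n}}{2n(2n-1)}(1+\alpha+\dots+\alpha^{n-2}).
\]
The series also defines $k_W(1)\in[0,\infty]$. For a BSC, $k_W(\alpha)$ is an increasing Lipschitz function of $|\ell|$, uniformly in $\alpha$. For any linear code, with $W$ at coordinate $i$ and arbitrary BMS channels elsewhere,
\begin{equation}\label{eq:swap}
H(X|Y_{\sim i})-H(X|Y)=I(X_i;Y_i|Y_{\sim i})=C(W)-I(Y_i;Y_{\sim i})=C(W)-\E G_W(a_i^2).
\end{equation}
In particular, when $W$ is used at every coordinate,
\begin{equation}\label{eq:han}
I(X;Y)\ge\sum_iI(X_i;Y_i|Y_{\sim i})\ge C(W)\sum_i(1-\E a_i^2).
\end{equation}
Since also $F\le H(X_i|Y_{\sim i})$, the code $\code$ satisfies
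\begin{equation}\label{eq:crude}
C(W)(1-q)\le R-F,\qquad R-C(W)\le F\le\sqrt{1-q},\qquad \Delta\le\sqrt v .
\end{equation}
The next lemma is a strict form of Mrs.\ Gerber's lemma \cite{WZ}.

\begin{lemma}\label{lem:compare}
(i) If $C(W)=C(W')$ and $k_W\ge k_{W'}$, then $F(W)\le F(W')$.

(ii) Let $B$ be the BSC of capacity $C(W)$. Then $k_W\ge k_B$. If $W$ is not a BSC, there is $\kappa>0$ such that $k_{W'}\ge k_B+\kappa$ on $[0,1]$ for all $W'$ in a neighborhood of $W$.
\end{lemma}
\begin{proof}
For (i), change one coordinate at a time and use \eqref{eq:swap}. For (ii), fix $\alpha$ and view $k$ and $C$ of a BSC as power series in $\theta^2$. The ratios of their coefficients, $0,1,1+\alpha,\dots$, are nondecreasing and not constant. Hence $dk/dC$ is strictly increasing, and $k$ is a strictly convex function of $C$. Jensen's inequality gives $k_W\ge k_B$, strictly unless $W$ is a BSC. The uniform statement follows because $(W',\alpha)\mapsto k_{W'}(\alpha)$ is lower semicontinuous and $k_B$ is continuous.
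\end{proof}

\noindent\textbf{Two Properties of RM Codes.} Let $\code_T$ be the subcode supported on a set $T$, and put
\[
d=N\exp(-2\sqrt{m\ln m}).
\]

\begin{lemma}\label{lem:wei}
For every $T$, $\ \ln|\code_T|\le R|T|-cm^{-1/2}\min(|T|,N-|T|)$.
\end{lemma}
\begin{proof}
Call an integer heavy if its binary expansion has at least $m-r$ ones. By Wei's theorem \cite{Wei}, in the form given in \cite{HP}, $\dim\code_T$ is at most the number of heavy integers in $[0,|T|)$. The heavy integers have densities $K/N\mp2^{-m}\binom{m-1}r$ in the lower and upper halves of $[0,N)$, and $2^{-m}\binom{m-1}r\gtrsim m^{-1/2}$. If $|T|\le N/2$, then $[0,|T|)$ is a down-set of the lower half-cube. Otherwise $[|T|,N)$ is an up-set of the upper half-cube. The heavy integers form an up-set, so Harris' inequality gives the claim in both cases.
\end{proof}

\begin{lemma}\label{lem:light}
For fixed $z\in(0,1)$, $\ \sum_{x\in\code,\,0<|x|\le d}z^{|x|}\le1/N$. The same holds for $\code^\perp$.
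\end{lemma}
\begin{proof}
We use the derivative method of \cite{KLP}. Let $|x|=w\le d$, choose $n$ with $4w\le2^n<8w$, and let $\Pi:\mathbb F_2^m\to\mathbb F_2^n$ be a uniform linear surjection. Summing $x$ over the fibers of $\Pi$ gives a word $x_\Pi\in\RM(r-m+n,n)$. By Hoeffding's inequality this code has dimension at most $2^n/m^2$. For each point $i$ we have $x_\Pi(\Pi i)=x_i$ with probability at least $3/4$. By a union bound over $i$, some choice of $9m$ maps recovers all of $x$ by majority vote. Hence there are at most $2^{9m(m^2+8w/m^2)}$ codewords of weight $w$. This is $e^{o(w)}$, because $w\ge2^{m-r}=N^{1/2-o(1)}$. The dual code also has order $m/2+O(\sqrt m)$.
\end{proof}

\noindent\textbf{Gaussian Inequalities.} Let $\xi$ be a standard Gaussian vector and $\OU g(y)=\E g(\sqrt{1-\tau}\,y+\sqrt\tau\xi)$, where $0<\tau<1$. Norms refer to the standard Gaussian measure. We use the following dimension-free facts \cite{BGL,BL}.
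\begin{itemize}
\item[(G1)] Hypercontractivity: $\|\OU g\|_2\le\|g\|_{2-\tau}$.
\item[(G2)] The logarithmic Sobolev inequality, in the form $2\E|\nabla g|^2\ge\|g\|_2^2\ln(\|g\|_2^2/\|g\|_1^2)$.
\item[(G3)] The reverse Poincar\'e inequality: $\tau|\OU\nabla g|^2\le\OU(g^2)-(\OU g)^2$.
\item[(G4)] Ledoux's inequality: $\|g-\OU^2g\|_1\lesssim\sqrt\tau\,\E|\nabla g|$.
\item[(G5)] Talagrand's inequality: a probability measure $\mu$ with density $h$ relative to a Gaussian of covariance $\tau I$ can be coupled to that Gaussian with mean squared distance at most $2\tau\int\ln h\,d\mu\le\tau^2\int|\nabla\ln h|^2d\mu$.
\item[(G6)] The Brascamp-Lieb inequality: under a density $e^{-U}$ with $\nabla^2U\succ0$, $\ \Var g\le\E\langle\nabla g,(\nabla^2U)^{-1}\nabla g\rangle$.
\end{itemize}

\section{Main Statement}
Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{thm:main}
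Let $W_m$ be BMS channels converging to a channel $W_*$ that is not a BSC. Let $\RM(r_m,m)$ have rate $R_m\to C(W_*)$. Then
\[
\PM(W_m)=\Phi\left(\sqrt{\frac N{V(W_*)}}\,\big(R_m-C(W_m)\big)\right)+o(1).
\]
\end{theorem}
The lower bound holds for every code \cite{Strassen,PPV}. We let the channel vary with $m$ because consecutive RM rates are about $1/\sqrt m$ apart.

\smallskip
\noindent\textbf{Optimal Transition on the BEC.}
\begin{corollary}
If $K/N\to R_0\in(0,1)$, then on the BEC with erasure probability $p$, uniformly in $p$,
\[
\PM(p)=\Phi\left(\frac{Np-(N-K)}{\sqrt{NR_0(1-R_0)}}\right)+o(1).
\]
Thus $\PM=1/2$ at $p=1-K/N+o(N^{-1/2})$, and the transition from $\delta$ to $1-\delta$ has width $(2\Phi^{-1}(1-\delta)+o(1))\sqrt{R_0(1-R_0)/N}$.
\end{corollary}
This follows from Theorem~\ref{thm:main} and monotonicity in $p$. It remains true if every ambiguous erasure pattern counts as an error, as in \cite{HKOPU}. To see this, let $n$ be the dimension of the subcode covered by the erasures. Then $\PM=\E(1-2^{-n})$, and counting erasures gives $\Pr(n\ge m)\ge\PM-o(1)$. Hence $\Pr(1\le n<m)\to0$.

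\smallskip
\noindent\textbf{The Two Main Steps.} We write $\varepsilon$ for any quantity bounded by $\exp(-c\sqrt m(\ln m)^{3/4})$ for some $c>0$, and $\Lambda$ for any quantity bounded by $\exp(O(\sqrt{m\ln m}))$. Both may change from line to line. Thus $\Lambda\varepsilon$, $\sqrt\varepsilon$ and $1/N$ are again of type $\varepsilon$, and $N/d$ is of type $\Lambda$.

\begin{prop}\label{prop:gap}
There is $c>0$, depending only on $W_*$, such that every sequence $W_m\to W_*$ satisfies $\Delta(W_m)\le\exp(-c\sqrt m(\ln m)^{3/4})$ for large $m$.
\end{prop}

Call a sequence $W_m\to W_*$ \emph{regular} if $C(W_m)\ge R-N^{-1/3}$ and the following holds. The LLR is supported on an interval $[-b,b]$, with $b\ge3$ and $e^b\le\Lambda$. On this interval it has a smooth density that is at least $1/\Lambda$ and is $\Lambda$-Lipschitz.

\begin{prop}\label{prop:aon}
For a regular sequence, $\nu\le\varepsilon$ and
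$\E\min\big\{\sum_ia_i^2,\ \sum_i(1-a_i^2)\big\}\le\varepsilon N$.
\end{prop}
These are proved in Sections~\ref{sec:gap} and~\ref{sec:aon}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All channels in this proof converge to $W_*$. So $\E|\theta|$ and the Bhattacharyya parameter $Z=\E e^{-\ell/2}$ stay away from $1$.

\emph{Step 1: a regular sequence satisfies $\E f\le\E D_++\varepsilon\sqrt N$.}
Let $\mathcal U=\{\sum_ia_i^2\le N/2\}$. By Proposition~\ref{prop:aon} and \eqref{eq:boolean}, $\E[\ind_{\mathcal U^c}\sum_i\pi_i]\le\varepsilon N$. So on $\mathcal U^c$, outside an event of probability $\varepsilon$, we have $\mu_\ell(|x|\le d)\ge3/4$. By Lemma~\ref{lem:light} with $z=Z$, the sum of $e^{-\langle x,\ell\rangle/2}$ over codewords with $0<|x|\le d$ is at most $1$, except with probability $1/N$. When both hold, $e^f\le8/3$, and so $f\le1$.

To treat $\mathcal U$, send a uniform codeword and condition on the magnitudes $|\ell_i|$. The received signs $\omega\in\{\pm1\}^N$ have density
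\[
\rho(\omega)=\sum_{x\in\code^\perp}\prod_{i:x_i=1}|\theta_i|\omega_i
\]
relative to the uniform measure. The function $g=\sqrt\rho\,\ind_{\mathcal U}$ is invariant under flipping the signs on a codeword, so its Fourier transform is supported on $\code^\perp$.

Let $\omega'$ be $\omega$ with coordinate $i$ flipped. The ratio $\rho(\omega')/\rho(\omega)$ equals $\big(\frac{1+|\theta_ia_i|}{1-|\theta_ia_i|}\big)^{\pm1}\le\Lambda$. If both points lie in $\mathcal U$, then $(g(\omega)-g(\omega'))^2\le\Lambda\rho(\omega)a_i^2$. The flip changes each $|\lambda_j|$ by at most $2b$, and hence each $1-a_j^2$ by a factor of at most $\Lambda$. So if $\omega\notin\mathcal U$ and $\omega'\in\mathcal U$, then $\sum_j(1-a_j^2)\ge N/\Lambda$ at $\omega$, while $(g(\omega)-g(\omega'))^2\le\Lambda\rho(\omega)$. Summing over the edges of the cube,
\[
\E\sum_x|x|\,\hat g(x)^2\le\Lambda\,\E\min\Big\{\sum_ia_i^2,\sum_i(1-a_i^2)\Big\}\le\varepsilon N .
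\]
Let $g_0$ be the part of $g$ of degree at most $d/2$. Then $\E\|g-g_0\|^2\le\varepsilon$, where the norm refers to the uniform measure. The Fourier coefficients of $g_0^2$ vanish above degree $d$ and are bounded by $\|g_0\|^2\le1$. Lemma~\ref{lem:light} for $\code^\perp$, with $z=\E|\theta|$, gives $\E\langle\rho,g_0^2\rangle\le2$. On $\mathcal U\cap\{\rho\ge N\}$, either $g_0^2\ge N/4$ or $\rho\le4(g-g_0)^2$. Therefore
\[
\Pr(\mathcal U,\ \rho\ge N)\le8/N+4\E\|g-g_0\|^2\le\varepsilon .
\]
Since $f=D+\ln\rho$, we have shown that $f\le D_++\ln N$ with probability $1-\varepsilon$. The Efron-Stein inequality gives $\Var(f-D_+)\le\Lambda N$, and the claim follows from Cantelli's inequality.

\emph{Step 2: removing regularity.} Let $\delta=\exp(-5\sqrt{m\ln m})$. We claim that every sequence $W_m\to W_*$ with $C(W_m)\ge R-N^{-1/3}$ satisfies
\begin{equation}\label{eq:L1}
\E|f-D_+|\lesssim\delta\sqrt N .
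\end{equation}
Put $b=2\ln(1/\delta)$. Start from the law of $|\ell|$ under $(1-\delta)W_m+\delta B'$, where $B'$ is a BSC, and truncate $|\ell|$ at $b$. Add independent symmetric noise with a fixed smooth density scaled to $[-\delta^2,\delta^2]$, reflecting at $0$ and $b$. Then, with probability $\delta^2$, replace the result by a uniform point of $[0,b]$. Call the resulting channel $W_m'$.

These operations change $C$ and $V$ by $O(b^2\delta^2)$ and increase $k$ by at most $O(b^2\delta^2)$. By continuity we can choose $B'$, with $C(B')\to C(W_*)$, so that $C(W_m')=C(W_m)$. Then $W_m'$ is regular and $V(W_m')=V(W_m)+O(\delta)$. By Lemma~\ref{lem:compare}(ii), $k_{W_m'}\le k_{W_m}-c\delta+O(b^2\delta^2)\le k_{W_m}$. Hence $F(W_m)\le F(W_m')$.

By the $L^1$ form of the Berry-Esseen theorem, $\E D_+$ differs by $O(1)$ from its value for a Gaussian with the same mean and variance. So its values for $W_m$ and $W_m'$ differ by $O(\delta\sqrt N)$. Step 1 now gives $\E(f-D_+)\lesssim\delta\sqrt N$ for $W_m$. Finally, $f-D_+\ge\min(0,\ln\rho)\ge-1/\rho$ and $\E\rho^{-1}\le1$. This proves \eqref{eq:L1}.

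\emph{Step 3: the error probability.} The probability that the decoder is correct while $f>m$ is at most $e^{-m}$. Also $\Pr(f<D-m)\le e^{-m}$. Thus $\PM\ge\Pr(D>2m)-2e^{-m}$, and the Berry-Esseen theorem gives the lower bound. For the upper bound we may assume $C(W_m)\ge R-N^{-2/5}$, since otherwise it is trivial.

Let $\eta=N^{-1/2}m^{-2}$. The receiver forms $Y^-$ by replacing each output, independently with probability $\eta$, by a fresh sample from the output distribution. This multiplies $|\theta|$ by $1-\eta$ and lowers the capacity by $O(\eta\ln(1/\eta))=o(N^{-1/2})$. Put $h=\sqrt{\delta N}$ and let $\mathcal L=\{x:\Pr(x|Y^-)\ge e^{-h}\}$, a list of at most $e^h$ codewords. By \eqref{eq:L1} for the degraded channel,
\[
\Pr(X\notin\mathcal L)\le\Phi\big(\sqrt{N/V(W_*)}(R-C(W_m))\big)+o(1).
\]
The receiver outputs the member of $\mathcal L$ that is most likely given $Y$. By Lemma~\ref{lem:light}, competitors within distance $d$ of $X$ cause an error with probability at most $1/N$.

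For the other competitors, condition on $(X,Y^-)$ with $X\in\mathcal L$. The remaining information consists of the replaced positions and their original outputs. Whatever $X_i$ and $Y_i^-$ are, position $i$ was replaced with conditional probability at least $\eta/2$. So this information comes from independent channels with Bhattacharyya parameters at most $1-\eta(1-Z)/2$. A fixed competitor at distance more than $d$ starts with posterior odds at most $e^h$, and so it wins or ties with probability at most $e^{h/2-c\eta d}$. The union bound over $\mathcal L$ tends to zero, because $h=o(\eta d)$.
\end{proof}

\section{Estimating the Equivocation via Hypercontractivity}\label{sec:gap}
We now prove Proposition~\ref{prop:gap}. We begin with an estimate that holds at some distance from capacity. Its proof follows the nesting arguments of \cite{RP,AS}, in the recursive form of Pfister and Reeves \cite{PR}. We need it on both sides of capacity.

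\begin{lemma}\label{lem:start}
There are $c_1,u_1>0$ such that every BMS channel $W$ of capacity $R+u$, with $m^{-1/3}\le|u|\le u_1$, satisfies $\Delta(W)\le\exp(-c_1|u|\sqrt m\ln m)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:compare} we may take $W$ to be a BSC. Let $q_n$ be the value of $q$ for $\RM(r,n)$. View the extrinsic estimate $a$ at the origin as a function of the noise on $\mathbb F_2^n\setminus\{0\}$, with biased Fourier coefficients $\hat a(S)$. It has mean $q_n$ and variance $q_n(1-q_n)$, and it is invariant under $GL_n(\mathbb F_2)$. Put
\[
\kappa_n=\frac1{q_n(1-q_n)}\sum_{S\ne\emptyset}\frac{\hat a(S)^2}{|S|+1}\le\frac12 .
\]
The restriction of $\RM(r,n+1)$ to a hyperplane through the origin is $\RM(r,n)$. Let $\bar a$ be the average of the resulting estimates over all such hyperplanes. A set $S$ lies in at most a fraction $1/(|S|+1)$ of them. Cauchy-Schwarz, applied to each Fourier coefficient, gives $\Var\bar a\le\kappa_nq_n(1-q_n)$. Optimality of the conditional mean gives $q_{n+1}\ge(\E\bar a)^2/\E\bar a^2$. Therefore
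\begin{equation}\label{eq:odds}
\frac{q_{n+1}}{1-q_{n+1}}\ge\frac1{\kappa_n}\cdot\frac{q_n}{1-q_n}.
\end{equation}
Let $j=\lfloor|u|\sqrt m/10\rfloor$. For $|n-m|\le2j$, the rate of $\RM(r,n)$ is within $|u|/4$ of $R$. By \eqref{eq:crude}, $q_n\ge u/2$ in this range if $u>0$, and $1-q_n\ge u^2/4$ if $u<0$. Apply \eqref{eq:odds} $j$ times with $\kappa_n\le1/2$. For $|n-m|\le j$ we obtain $1-q_n\le e^{-cm^{1/6}}$ if $u>0$, and $q_n\le e^{-cm^{1/6}}$ if $u<0$. The same holds for the BSC whose capacity is larger by $|u|/4$; we mark its quantities with a prime.

We claim that $\kappa_n\le2m^{-1/7}$ for $|n-m|\le j$. It suffices to show that the degrees $1,\dots,l=\lfloor m^{1/7}\rfloor$ carry at most a fraction $m^{-1/7}$ of the variance. If $u>0$, hypercontractivity on the biased cube \cite{OD} bounds their weight by $e^{O(l)}\|1-a\|_{4/3}^2\le e^{O(l)}(1-q_n)^{3/2}$, which is enough.

If $u<0$, write $Y=Y'\oplus z$, where $z$ is independent noise with crossover probability $\asymp|u|$. Let $X_0\in\{\pm1\}$ be the bit at the origin, and let $\hat X,\hat X'$ be its extrinsic conditional means given $Y,Y'$. Then $a=X_0\hat X$. For any function $g$,
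\[
\E[a\,g(z)]=\E[\hat X'\hat Xg(z)]\le\sqrt{q_nq_n'}\,\|g\|_2 .
\]
So $\|\E[a|z]\|_2^2\le q_nq_n'$. A noise bit of $Y$ has squared correlation at least $1/m$ with the corresponding bit of $z$. Hence the weight of $a$ on degrees at most $l$ is at most $m^lq_nq_n'$, which is again enough.

Another $j$ applications of \eqref{eq:odds} give $v\le(2m^{-1/7})^j$ at $n=m$. Now use $\Delta\le\sqrt v$.
\end{proof}

\noindent\textbf{A Family of Channels.} Put $u_*=(\ln m)^{-1/4}$. We construct channels $W_{\sigma,u}$ of capacity $R+u$, for $\sigma\in[0,1]$ and $|u|\le u_*$, such that $k_{W_{\sigma,u}}\le k_{W_m}$ and
\begin{equation}\label{eq:derivs}
\partial_\sigma F\gtrsim\nu,\qquad-\partial_uF\asymp1-q,\qquad1+\partial_uF\asymp q .
\end{equation}
Take $B$ and $\kappa$ from Lemma~\ref{lem:compare}(ii) for $W_*$. Let $A_1=B$. Let $A_0$ be a mixture of two BSCs close to $B$, with the same capacity as $B$ and $k_B<k_{A_0}<k_B+\kappa/2$ on $[0,1]$. Multiply the LLR magnitudes of both by $1-\eta$, for a small constant $\eta$. Then add an independent Gaussian observation of signal-to-noise ratio $t$, which adds $2t+2\sqrt t\,\xi$ to the LLR. Call the results $A_{0,t}$ and $A_{1,t}$. Define
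\[
W_{\sigma,u}=(1-\sigma)A_{0,t}+\sigma A_{1,t},
\]
with $t=t(\sigma,u)$ chosen to give capacity $R+u$. For fixed $\eta$ and large $m$ we have $t\asymp1$ and $\partial_ut\asymp1$. By taking $\eta$ small we make $C$ and $k$ of $A_{j,t}$ as close as we wish to those of $A_j$. In particular $k_{W_{\sigma,u}}\le k_B+\kappa\le k_{W_m}$.

A uniform sign observed through $W_{\sigma,u}$ and through a BSC with $\theta^2=\alpha$ has minimum mean square error
\[
\mmse(\alpha)=(1-\alpha)\,\E\frac{1-\theta^2}{1-\theta^2\alpha},
\]
where the expectation refers to $W_{\sigma,u}$. Hence $h(\alpha)=\mmse(\alpha)/\mmse(0)$ satisfies $h\asymp1-\alpha$, $1-h\asymp\alpha$ and $|1-\alpha-h|\lesssim\alpha(1-\alpha)$, uniformly for small $\eta$. The I-MMSE formula \cite{GSV} and \eqref{eq:swap} give, with $\alpha=a_i^2$,
\begin{align*}
\partial_uF&=-\E h(\alpha),\\
\partial_\sigma F&=\E\big[\alpha(1-\alpha)(k_{A_{0,t}}-k_{A_{1,t}})(\alpha)\big]+\big(C(A_{0,t})-C(A_{1,t})\big)\E[1-\alpha-h(\alpha)].
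\end{align*}
For small $\eta$, which we now fix, this proves \eqref{eq:derivs}.

We record three more facts. First, all exponential moments of $|\ell_i|$ are bounded. Second, $\ell_i=\psi(z_i)$ with $z_i$ standard Gaussian and $\psi'\asymp1$. Indeed, the increasing transport map satisfies $\psi(z)=2\sqrt t\,z+O(1)$. For $z\ge0$, $\psi'(z)/(2\sqrt t)$ is the Gaussian hazard rate at $z$ divided by an average of Gaussian hazard rates at points $z+O(1)$. For $z<0$ use left tails.

Third, fix $\sigma$ and let $t$ increase along a Brownian path. The extrinsic conditional mean is then a martingale with quadratic variation $4|\nabla_\ell a_i|^2dt$. For even $\Theta\in C^2$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\frac d{dt}\E\,\Theta(a_i)=2\,\E\,\Theta''(a_i)|\nabla_\ell a_i|^2 .
\end{equation}
In particular $q$ increases with $u$.

\smallskip
In the next two lemmas $\sigma$ is fixed. Let $Q(t)=\E(1-2\pi_i)^2$ and
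\[
\Omega(t)=Q(t+N^{-1/4})-Q(t)+N^{-1/4}.
\]
Since $Q$ is increasing and bounded, $\int\Omega\,du\lesssim N^{-1/4}$.

\begin{lemma}\label{lem:stable}
Let $\ell$ and $\ell'$ each be i.i.d.\ with law $W_{\sigma,u}$, coupled in any way such that $\E|\ell-\ell'|^2\lesssim1$. Then $\sum_i\E|a_i(\ell)-a_i(\ell')|\lesssim N\sqrt{\Omega(t)}$.
\end{lemma}
\begin{proof}
Let $X\in\{\pm1\}^N$ be an independent uniform codeword, and put $Y_i=X_i\ell_i$ and $Y_i'=X_i\ell_i'$. Let $Y''=Y'+2\delta X+2\sqrt\delta\,\xi$ with $\delta=N^{-1/2}$. This is an LLR vector for the parameter $t+\delta$. The Gaussian capacity bound gives
\[
I(X;Y''|Y)\le\E|Y'-Y+2\delta X|^2/(8\delta)\lesssim\sqrt N .
\]
Let $\hat X=\E[X|Y,Y'']$, and let $G$ be a fresh Gaussian observation of $X$ with signal-to-noise ratio $\gamma=N^{-1/4}$. By the I-MMSE formula,
\[
\frac\gamma2N\big(1-Q(t+\gamma)\big)\le I(X;G|Y)\le I(X;Y''|Y)+I(X;G|Y,Y'')\le O(\sqrt N)+\frac\gamma2\big(N-\E|\hat X|^2\big).
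\]
Thus $\E|\hat X|^2\le NQ(t)+O(N\Omega)$. By Pythagoras, $\E[X|Y]$ and $\E[X|Y'']$ are within mean squared distance $O(N\Omega)$ of $\hat X$. The mean squared distance between $\E[X|Y'']$ and $\E[X|Y']$ is $N(Q(t+\delta)-Q(t))\le N\Omega$. Hence $\E|\pi(\ell)-\pi(\ell')|^2\lesssim N\Omega$. The claim follows by Cauchy-Schwarz from
\[
|a_i(\ell)-a_i(\ell')|\le2e^{|\ell_i|}|\pi_i(\ell)-\pi_i(\ell')|+|\ell_i-\ell_i'|.\qedhere
\]
\end{proof}

The next lemma is the central estimate: a gradual transition forces $\nu$ to be large. Its use of hypercontractivity is modeled on \cite{KKL,BKS}. Our functions are not monotone, and we use the symmetry of the Hessian of $f$ instead.

\begin{lemma}\label{lem:central}
Let $\mathcal J\subset[-u_*,u_*]$ be a closed interval of length $w$ on which $q-1/2$ does not change sign and $v_0/2\le v\le v_0\le1/2$. Put $L=\ln(1/v_0)$. If $v_0,w\ge\exp(-m^{2/3})$ and $wL\le3u_*$, then
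\[
\int_{\mathcal J}\nu\,du\gtrsim\frac{v_0w^2}\tau,\qquad\text{where}\quad\frac1\tau=\min\big\{L^{24/25}w^{-1/25},\ m^{9/10}\big\}.
\]
\end{lemma}
\begin{proof}
Put $\gamma=(L\tau)^5$. The hypotheses give $m^{-5}\le\gamma=o(1)$, $\tau=o(1)$ and $w/\tau\le\gamma^4$. Suppose that the integral is at most $c_0v_0w^2/\tau$, for a small constant $c_0$.

Let $\chi$ be an even $O(1/\gamma)$-Lipschitz function with values in $[0,1]$, equal to $1$ for $2\gamma\le|a|\le1-2\gamma$ and to $0$ unless $\gamma\le|a|\le1-\gamma$. Let $\chi_i=\chi(a_i)$, and let $\zeta_i$ be the indicator of $1/3\le a_i\le2/3$. Then $\E\chi_i\lesssim\nu/\gamma^2$ and $\E\zeta_i\lesssim\nu$, and $\nabla\phi_i$ vanishes where $\zeta_i=0$. Derivatives are taken in the Gaussian variables $z$. They are comparable to derivatives in $\ell$.

\emph{Choice of $u$.} The closed set where $\nu\le2c_0v_0w/\tau$ fills at least half of $\mathcal J$. Integrate \eqref{eq:ito} over its convex hull. The choice $\Theta(a)=a^2$ gives $\int\E|\nabla a_i|^2du\lesssim v_0$. Next take $\Theta''=1-\chi$ with $\Theta(0)=\Theta'(0)=0$. Then
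\[
0\le\Theta(a)\lesssim a^2(1-a^2)+\gamma a^2,\qquad0\le\Theta(1)-\Theta(a)\lesssim\gamma(1-a^2).
\]
Using the first bound if $q\le1/2$ and the second otherwise, we get $\int\E(1-\chi_i)|\nabla a_i|^2du\lesssim\gamma v_0$. By Markov's inequality we can fix $u\in\mathcal J$ with
\begin{equation}\label{eq:goodu}
\nu\le\frac{2c_0v_0w}\tau\le\gamma^4v_0,\qquad\E|\nabla a_i|^2\lesssim\frac{v_0}w,\qquad\E(1-\chi_i)|\nabla a_i|^2\lesssim\frac{\gamma v_0}w,\qquad\Omega\le N^{-1/5}.
\end{equation}
Write $z=\sqrt{1-\tau}\,y+\sqrt\tau\xi$, so that $\OU$ is conditional expectation given $y$. Let $M_{ij}=\OU\partial_j\phi_i$, and let $M_i$ be the $i$th row. It does not depend on $y_i$, and $M_{ii}=0$. By (G3) and \eqref{eq:boolean},
\begin{equation}\label{eq:rows}
|M_i|^2\le1/\tau,\qquad\E|M_i|^2\lesssim v_0/\tau .
\end{equation}

\emph{A lower bound.} Let $g=\phi_i$ if $q\le1/2$, and $g=1-\phi_i$ otherwise. By \eqref{eq:boolean}, both $\E g$ and $\E g^2$ equal $(1+o(1))v$. By (G4), Cauchy-Schwarz and \eqref{eq:goodu},
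\[
\|g-\OU^2g\|_1\lesssim\sqrt{\tau\nu v_0/w}\lesssim\sqrt{c_0}\,v_0 .
\]
For small $c_0$ it follows that $\|\OU^2g\|_2^2\ge0.9v$, while $\|\OU^2g\|_1=(1+o(1))v$. Since $|\nabla\OU^2g|\le|\OU M_i|$, (G2) yields
\begin{equation}\label{eq:lower}
\E|\OU M_i|^2\gtrsim v_0L .
\end{equation}
We shall contradict this. Let $\Gamma_{ij}=\Cov(\zeta_i,\chi_j\,|\,y)$ and $\mathcal B=\{j:\OU\chi_j>\gamma\}$. Split $M_i=M_i^{(1)}+M_i^{(2)}+M_i^{(3)}$. The first part holds the entries with $\Gamma_{ij}>N^{-1/25}$. The second holds the remaining entries with $j\in\mathcal B$, and the third holds the rest.

\emph{The first part.} Given $y$, tilt the law of $z$ by the two densities $1\pm(\zeta_i-\OU\zeta_i)$. Both are at most $2$. By (G5) the tilted laws have a coupling $(z^+,z^-)$ with $\E|z^+-z^-|^2\lesssim1$, and
\[
2\Gamma_{ij}=\E[\chi_j(z^+)-\chi_j(z^-)\,|\,y].
\]
If we exchange $z^+$ and $z^-$ with probability $1/2$, both become standard Gaussian. Lemma~\ref{lem:stable} therefore gives $\sum_j\E|\Gamma_{ij}|\lesssim\gamma^{-1}N^{9/10}$. By double transitivity the terms with $j\ne i$ are equal. So $\Pr(\Gamma_{ij}>N^{-1/25})\le N^{-1/25}$ for each of them. Applying (G1) and H\"older's inequality to each entry,
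\[
\E|\OU M_i^{(1)}|^2\le N^{-\tau/50}\,\E|M_i|^2\lesssim\gamma v_0/\tau .
\]

\emph{The second part.} Put $\beta_i=\psi'(z_i)s(\ell_i)$. By \eqref{eq:boolean}, $\partial_if=-\beta_i(1-\phi_i)+r_i$ with $\E r_i^2\lesssim\nu$. The symmetric matrix $H_{ij}=\OU\partial_i\partial_jf$ satisfies
\[
H_{ij}=(\OU\beta_i)M_{ij}+\OU\partial_jr_i\qquad(j\ne i).
\]
By (G3), $\E|\OU\nabla r_i|^2\lesssim\nu/\tau$. Since $\partial_jf$ is bounded, (G3) also gives $\sum_iH_{ij}^2\lesssim1/\tau$ for every column $j$. Moreover $\Pr(j\in\mathcal B)\lesssim\nu/\gamma^3\le\gamma v_0$. Sum over the columns in $\mathcal B$ and use transitivity to get
\[
\E(\OU\beta_i)^2|M_i^{(2)}|^2\lesssim\gamma v_0/\tau .
\]
The variable $\OU\beta_i$ depends only on $y_i$, and $\E(\OU\beta_i)^{-2}\le\E\beta_i^{-2}\lesssim1$. By \eqref{eq:rows} and independence, $\E(\OU\beta_i)^{-2}|M_i|^2\lesssim v_0/\tau$. Cauchy-Schwarz now gives $\E|M_i^{(2)}|^2\lesssim\sqrt\gamma\,v_0/\tau$.

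\emph{The third part.} For $j\ne i$, the derivatives of $a_i$ and of $1-2\pi_i$ in $\ell_j$ agree up to a factor $e^{\pm|\ell_i|}$. Symmetry of the Hessian of $f$ gives $|\partial_ja_i|\lesssim e^{|\ell_i|+|\ell_j|}|\partial_ia_j|$, and hence
\[
(\partial_ja_i)^2(1-\chi_j)\lesssim\big(e^{|\ell_i|}|\partial_ja_i|\big)\big(e^{|\ell_j|}|\partial_ia_j|(1-\chi_j)\big).
\]
In each bracket the exponential is independent of the other factors. Sum over $i$ and $j$, and use Cauchy-Schwarz, transitivity and \eqref{eq:goodu}. The result is
\[
\sum_j\E(\partial_j\phi_i)^2(1-\chi_j)\lesssim\sqrt\gamma\,v_0/w .
\]
An entry of the third part has $\OU(\zeta_i\chi_j)\le\gamma\OU\zeta_i+N^{-1/25}$. Write $\partial_j\phi_i=\zeta_i(1-\chi_j)\partial_j\phi_i+\zeta_i\chi_j\partial_j\phi_i$ and apply Cauchy-Schwarz given $y$:
\[
M_{ij}^2\le2(\OU\zeta_i)\,\OU\big[(\partial_j\phi_i)^2(1-\chi_j)\big]+2\big(\gamma\OU\zeta_i+N^{-1/25}\big)\OU\big[(\partial_j\phi_i)^2\big].
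\]
Sum over $j$, take square roots, and apply Cauchy-Schwarz in $y$. Since $v_0,w\ge N^{-o(1)}$,
\[
\E|M_i^{(3)}|\lesssim\sqrt{(\sqrt\gamma\,\nu+N^{-1/25})\,v_0/w}\lesssim\gamma^{1/4}v_0/\sqrt\tau .
\]
By the pointwise bound in \eqref{eq:rows}, $\E|M_i^{(3)}|^2\lesssim\gamma^{1/4}v_0/\tau$.

Altogether $\E|\OU M_i|^2\lesssim\gamma^{1/4}v_0/\tau=\gamma^{1/20}v_0L$. This contradicts \eqref{eq:lower}.
\end{proof}

Write $\Delta(\sigma,u)=\Delta(W_{\sigma,u})=\min(F,F+u)$. By \eqref{eq:derivs}, it is increasing in $\sigma$ and $1$-Lipschitz in $u$.

\begin{lemma}\label{lem:flow}
Let $m^{1/3}\le\beta\le m^{3/5}$ and $\sigma_1\in\{1/2,1\}$. Suppose that $\Delta(\sigma_1,u)\le20\beta^{-1}e^{-2\beta|u|}$ for $|u|\le u_*$. Then $\Delta(\sigma_1-1/2,u)\le e^{-\beta u_*/5}$ for $|u|\le u_*$.
\end{lemma}
\begin{proof}
Put $L_*=\beta u_*$, and for $\sigma\le\sigma_1$ let
\[
\mathcal E(\sigma)=\frac{\beta^2}{200}\int_{-u_*}^{u_*}\Delta(\sigma,u)e^{\beta|u|}du,\qquad\lambda(\sigma)=\ln\frac1{\mathcal E(\sigma)}\ge1 .
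\]
By the Lipschitz property it suffices to show $\lambda(\sigma_1-1/2)\ge L_*/2$. Suppose not. Then $\lambda\le L_*/2$ throughout $[\sigma_1-1/2,\sigma_1]$. Fix $\sigma$ in this range.

Since $\Delta(\sigma,0)\le20/\beta$, \eqref{eq:derivs} shows that $q=1/2$ at some $u_0=O(1/\beta)$. It also shows that
\begin{equation}\label{eq:tail}
\Delta(\sigma,u)\lesssim\beta^{-1}e^{-2L_*}+\int_u^{u_*}v\qquad(u\ge u_0),
\end{equation}
with the symmetric bound for $u\le u_0$. Moving outward from $u_0$, cut each side into intervals. End an interval when its length reaches $1/\beta$, when $v$ has halved, or at $\pm u_*$. Let the $n$th interval have length $w_n$. Let $v_n$ and $p_n$ be the values of $v$ and $e^{\beta|u-u_0|}$ at its inner end. Put $E_n=\beta^2v_np_nw_n^2$ and $L_n=\ln(1/v_n)$.

The ratio $v_n/p_n$ falls by a factor of at least $2$ from one interval to the next. So \eqref{eq:tail} gives, summing over the two sides,
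\[
\mathcal E\lesssim e^{-L_*}+\beta^2\sum_{j\le n}p_jw_jv_nw_n\le e^{-L_*}+\sum_{j\le n}2^{-(n-j)/2}\sqrt{E_jE_n}\lesssim e^{-L_*}+\sum_nE_n .
\]
Intervals with $\min(v_n,w_n)\le e^{-3L_*}$ contribute $O(\beta^2e^{-2L_*})$ in total, and we discard them. Since $\mathcal E\ge e^{-L_*/2}$, the others still satisfy $\sum E_n\gtrsim\mathcal E$. Lemma~\ref{lem:central} applies to each of them, and by \eqref{eq:derivs}
\[
\mathcal E'(\sigma)\gtrsim\sum_n\frac{E_n}{\tau_n},\qquad\frac1{\tau_n}=\min\{L_n^{24/25}w_n^{-1/25},m^{9/10}\}\gtrsim\beta^{1/25}.
\]
If one of them has $L_n\le\lambda/2$ and $\beta w_n\ge\lambda^{-24}$, then $E_n\ge e^{-\lambda/2}\lambda^{-48}\gtrsim\lambda\mathcal E$. Otherwise all of them have $1/\tau_n\gtrsim\lambda^{24/25}\beta^{1/25}$. In both cases $\mathcal E'\gtrsim\lambda^{24/25}\beta^{1/25}\mathcal E$, that is,
\[
-\frac d{d\sigma}\lambda^{1/25}\gtrsim\beta^{1/25}.
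\]
Hence $\lambda(\sigma_1-1/2)\gtrsim\beta$. This contradicts $\lambda\le\beta u_*/2$, because $u_*\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Lemma~\ref{lem:start} and the Lipschitz property give the hypothesis of Lemma~\ref{lem:flow} for $\sigma_1=1$ and $\beta=m^{1/3}$. So $\Delta(1/2,u)\le\exp(-m^{1/3}u_*/5)$. Now take $\sigma_1=1/2$ and $\beta=(c_1/3)\sqrt m\ln m$. The hypothesis holds for $|u|\le m^{-1/3}$ by the bound just obtained, and for larger $|u|$ by Lemma~\ref{lem:start}. Thus $\Delta(0,u)\le\exp(-c\sqrt m(\ln m)^{3/4})$.

Let $u=C(W_m)-R$. If $|u|\le u_*$, Lemma~\ref{lem:compare}(i) gives $\Delta(W_m)\le\Delta(0,u)$. Otherwise Lemma~\ref{lem:start} applies directly.
\end{proof}

\section{Excluding Partial Decoding via the Brascamp-Lieb Inequality}\label{sec:aon}
Let $W=W_m$ be regular. Proposition~\ref{prop:aon} follows from three lemmas. The first and the last use perturbations
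\[
W^\eta=W+\eta(A_1-A_0),\qquad0\le\eta\le\varepsilon,
\]
where $A_0,A_1$ are now fixed channels with bounded LLR densities on $[-3,3]$. Since the density of $W$ is at least $1/\Lambda$, $W^\eta$ is a channel, and the quantile coupling satisfies $|\ell^\eta-\ell|\le\Lambda\eta$.

\begin{lemma}\label{lem:nu}
The channel $W$ has $\nu\le\varepsilon$.
\end{lemma}
\begin{proof}
Let $|\ell|$ be uniform on $[1,2]$ under $A_0$. Under $A_1$ let it be uniform on a short interval, placed so that the capacities agree. By Lemma~\ref{lem:compare}(ii), $k_{A_0}\ge k_{A_1}+c$ if the interval is short enough. Convexity of $f$ and $\partial_i^2f\le1/4$ give
\[
f(\ell^\eta)-f(\ell)\ge\sum_i\partial_if(\ell)(\ell_i^\eta-\ell_i)\ge\sum_i\big[f(\ell_i^\eta,\ell_{\sim i})-f(\ell)\big]-\Lambda\eta^2N .
\]
By \eqref{eq:swap}, $F(W^\eta)-F(W)\ge c\eta\nu-\Lambda\eta^2$. Choose $\eta^2$ equal to the bound in Proposition~\ref{prop:gap}. The left side is at most $\Delta(W^\eta)\le\eta^2$, and so $\nu\le\Lambda\eta$.
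\end{proof}

Let $T=\{i:\phi_i<1/2\}$ be the set of undecoded bits. We show next that the noise can be refreshed almost completely while $T$ stays almost fixed. The Markov chain in the proof is the proximal sampler of \cite{LST}, with a posterior sample added to the conditioning.

\begin{lemma}\label{lem:chain}
There is a coupling of $T$ with LLR vectors $\ell^*$ and $\tilde\ell$, each i.i.d.\ with law $W$, such that $\tilde\ell$ is independent of $T$ and
\[
\sum_i\E\big(\pi_i(\ell^*)-s(\tilde\ell_i)\ind_{i\in T}\big)^2\le\varepsilon N .
\]
\end{lemma}
\begin{proof}
Write $\ell_i=\psi(z_i)$ with $z$ standard Gaussian. Regularity gives $0<\psi'\le\Lambda$ and $|\psi''|\le\Lambda$. By Lemma~\ref{lem:nu} we can choose $\tau>0$ of type $\varepsilon$ with $\nu\le\tau^4$. Put $\varrho=\sqrt{1-\tau}$. Given $z$, draw $x\sim\mu_\ell$ and, independently, $y=\varrho z+\sqrt\tau\xi$. The density of $z$ given $(x,y)$ is proportional to
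\[
\exp\big(-|z-\varrho y|^2/(2\tau)-U_x(z)\big),\qquad U_x(z)=\langle x,\ell\rangle+f(\ell).
\]
Here $\partial_iU_x=\psi'(z_i)(x_i-\pi_i)$. Let $\Sigma$ be the covariance matrix of $\mu_\ell$, and $\Psi=\mathrm{diag}(\psi'(z_i))$. The Hessian $H$ of the negative log-density satisfies $H\succeq\Psi\Sigma\Psi+I/(2\tau)$. With $e_i$ the $i$th unit vector,
\[
\nabla_z\lambda_i=\Psi\Sigma e_i/\Sigma_{ii}-\Psi e_i,\qquad\text{so}\qquad\langle\nabla\lambda_i,H^{-1}\nabla\lambda_i\rangle\le2/\Sigma_{ii}+\Lambda\tau .
\]
The gradient of $\phi_i$ vanishes unless $a_i\in[1/3,2/3]$. This event has probability $O(\nu)$, and on it $1/\Sigma_{ii}\le\Lambda$. Hence (G6) gives
\begin{equation}\label{eq:BL}
\E\Var(\phi_i\,|\,x,y)\le\Lambda\nu .
\end{equation}
Together with \eqref{eq:boolean} and $\E\Var(z_i|x,y)\le\tau$, this yields
\begin{equation}\label{eq:score}
\E\Var(\partial_iU_x\,|\,x,y)\le\Lambda\tau .
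\end{equation}

Start from the vector $z^0$ that defines $T$. Given $z^j$, draw $x^j$ and $y^j=\varrho z^j+\sqrt\tau\xi^j$ as above. Then draw $z^{j+1}$ from the conditional law given $(x^j,y^j)$. This chain is stationary, and $z^j,z^{j+1}$ are conditionally i.i.d.\ given $(x^j,y^j)$. Run it for $n=\lceil m/\tau\rceil$ steps. By \eqref{eq:BL} and the triangle inequality in $L^2$,
\begin{equation}\label{eq:frozen}
\sum_i\E\big(\phi_i(z^n)-\phi_i(z^0)\big)^2\le\Lambda n^2\nu N\le\varepsilon N .
\end{equation}
Use (G5) to compare the law of $z^{j+1}$ with the Gaussian of covariance $\tau I$ and mean $\varrho y^j-\tau\E[\nabla U_{x^j}|x^j,y^j]$. By \eqref{eq:score}, we can realize the chain so that
\[
z^{j+1}=\varrho^2z^j+\sqrt\tau(\varrho\xi^j+\bar\xi^j)-\tau\nabla U_{x^j}(z^j)+\tau r^j,\qquad\E|r^j|^2\le\Lambda\tau N,
\]
where $z^0$ and all the $\xi^j,\bar\xi^j$ are independent standard Gaussian vectors.

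Unroll this recursion. The vectors $\nabla U_{x^j}(z^j)$ are martingale differences, because $x^j$ has conditional mean $\pi(z^j)$. Their total contribution has mean square at most $\Lambda N\tau^2\sum_j\varrho^{4j}\le\Lambda\tau N$. The contribution of the $r^j$ obeys the same bound, since $\tau\sum_j\varrho^{2j}\le1$. The terms $\xi^j,\bar\xi^j$ add up to a Gaussian vector of covariance $(1-\varrho^{4n})I$, and $\varrho^{4n}\le1/N$. So there is a standard Gaussian vector $\tilde z$, independent of $z^0$, with $\E|z^n-\tilde z|^2\le\varepsilon N$.

Take $\ell^*=\psi(z^n)$ and $\tilde\ell=\psi(\tilde z)$. The claim follows from \eqref{eq:frozen} and from \eqref{eq:boolean}, applied at $z^0$ and at $z^n$.
\end{proof}

\begin{lemma}\label{lem:subcode}
$\E\ln|\code_T|\ge R\,\E|T|-\varepsilon N$.
\end{lemma}
\begin{proof}
Let $|\ell|$ be uniform on $[2,3]$ under $A_0$ and on $[0,1]$ under $A_1$. Put $c_2=C(A_0)-C(A_1)$, and note that $G_{A_0}(\alpha)-G_{A_1}(\alpha)\ge c\alpha$. Let $H_T(\eta)$ be the equivocation $H(X|Y)$ of the code $\code_T$ over $W^\eta$, for a fixed set $T$.

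In the coupling of Lemma~\ref{lem:chain}, draw $x\sim\mu_{\ell^*}$, and let $\ell^\eta$ be quantile-coupled to $\tilde\ell$. Thus $\ell^\eta$ is independent of $T$. Channel symmetry gives $\E\,s(\tilde\ell_i)\tilde\ell_i=0$. Since $\imath'=s$ and $|\imath''|\le1/4$,
\[
-\E\,s(\tilde\ell_i)\ell_i^\eta\ge\E\big[\imath(\tilde\ell_i)-\imath(\ell_i^\eta)\big]-\Lambda\eta^2=c_2\eta-\Lambda\eta^2 .
\]
By Lemma~\ref{lem:chain},
\begin{equation}\label{eq:energy}
-\E\sum_{i\in T}x_i\ell_i^\eta\ge c_2\eta\,\E|T|-(\Lambda\eta^2+\varepsilon)N .
\end{equation}
The same lemma shows that, with probability $1-\varepsilon$, the word $x$ has at most $\varepsilon N$ ones outside $T$. The codewords with this property form a family of at most $e^{\varepsilon N}$ cosets $\mathcal A$ of $\code_T$, which depends only on $T$.

For such a coset put $Z_{\mathcal A}=\sum_{x'\in\mathcal A}\exp(-\sum_{i\in T}x_i'\ell_i^\eta)$. The ratio $Z_{\mathcal A}/Z_{\code_T}$ is the likelihood ratio, on the coordinates in $T$, of a uniform input from $\mathcal A$ against one from $\code_T$. It is invariant under $\code_T$, so its expectation given $T$ is at most $1$. By Jensen's inequality,
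\[
\E\ln\sum_{\mathcal A}Z_{\mathcal A}\le\E H_T(\eta)+\varepsilon N .
\]
This logarithm is nonnegative, and it dominates $-\sum_{i\in T}x_i\ell_i^\eta$ when $x$ lies in one of the cosets. Since $|\ell_i^\eta|\le b$, the exceptional event costs only $\varepsilon N$. Also $H_T(0)\le NF(W)\le\varepsilon N$, by Proposition~\ref{prop:gap} and because $f$ can only decrease on passing to a subcode. So \eqref{eq:energy} gives
\begin{equation}\label{eq:slope}
\E[H_T(\eta)-H_T(0)]\ge c_2\eta\,\E|T|-(\Lambda\eta^2+\varepsilon)N .
\end{equation}
This $\varepsilon$ does not depend on $\eta$, and we choose $\eta=\sqrt\varepsilon$.

Let $q_i(t)$ be the mean square of the extrinsic estimate of bit $i$ for $\code_T$ over $W^t$. By \eqref{eq:swap},
\[
H_T'(t)\le c_2|T|-c\sum_{i\in T}q_i(t).
\]
Comparing with \eqref{eq:slope}, we find $t\in[0,\eta]$ such that $\E\sum_{i\in T}q_i(t)\le\varepsilon N$. Now \eqref{eq:han}, applied to $\code_T$, gives
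\[
\E\ln|\code_T|\ge C(W^t)\big(\E|T|-\varepsilon N\big)\ge R\,\E|T|-\varepsilon N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aon}]
The bound on $\nu$ is Lemma~\ref{lem:nu}. Lemmas~\ref{lem:wei} and~\ref{lem:subcode} give $\E\min(|T|,N-|T|)\le\varepsilon N$. By \eqref{eq:boolean}, $\E|a_i^2-\ind_{i\notin T}|\lesssim\nu$ for every $i$, and the claim follows.
\end{proof}

\end{document}
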